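\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}

\theoremstyle{plain}
\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[sibling=theorem]{proposition}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[sibling=theorem]{question}
\declaretheorem[style=definition,sibling=theorem]{definition}
\declaretheorem[numbered=no,style=definition]{remark}
\declaretheorem[numbered=no,style=definition]{example}
\numberwithin{equation}{section}

\begin{document}
\title{Attached Curves at Hyperbolic Complex Tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Klingenberg proved that a real analytic surface in $\CC^2$ with a
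  Diophantine hyperbolic complex tangent has an attached curve, i.e.,
  a complex curve which meets the surface in two real curves crossing
  at the complex tangent. By work of P\"oschel and of Gong and
  Stolovitch the Brjuno condition suffices. We prove that the Brjuno
  condition is optimal: for every irrational rotation number which
  violates it, almost every cubic perturbation of any given surface
  has no attached curve. We also prove that it is optimal for the
  existence of complex invariant curves through elliptic fixed points
  of real analytic area-preserving maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of Results}
Let $M$ be a real analytic surface in $\CC^2$ whose tangent plane at
the origin is a complex line. Apart from degenerate cases, there are
holomorphic coordinates $(z,z_2)$ in which $M$ is given by
\begin{equation}
  \label{eq:surface}
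  z_2 = p(z,\bar z) = z\bar z + \gamma (z^2+\bar z^2) + O(|z|^3),
\end{equation}
where $p$ is a convergent power series with complex coefficients. The
number $\gamma \ge 0$ is the \emph{Bishop invariant} of $M$.

In 1965, Bishop showed that in the elliptic case $\gamma<1/2$ the
origin is surrounded by the boundaries of a family of small analytic
disks \cite{Bis65}. For $0<\gamma<1/2$, Moser and Webster found a
convergent normal form \cite{MW83}, and the surfaces with $\gamma=0$
were classified by Huang and Yin \cite{HY09}. We refer to \cite{GS26}
for a survey of these results and of the parabolic case $\gamma=1/2$.

Our subject is the hyperbolic case $\gamma>1/2$. Here $M$ is locally
polynomially convex \cite{FS91}, so there are no small disks. Instead,
the quadric $z_2 = z\bar z+\gamma(z^2+\bar z^2)$ meets the complex
line $z_2=0$ in two real lines, and one can ask whether this
configuration survives the terms of higher order. We call a germ $X$
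of an irreducible complex curve at the origin an \emph{attached curve}
of $M$ if $X \cap M$ contains two distinct germs of nonsingular real
analytic curves through the origin. The two real curves are called
\emph{asymptotic curves}.

The existence of attached curves is a problem of small divisors. Write
\begin{equation}
  \label{eq:alpha}
  \gamma^{-1} = 2\cos \pi\alpha, \qquad 0<\alpha<1/2,
\end{equation}
and call $\alpha$ the \emph{rotation number} of $M$. Throughout the
paper $\alpha$ is irrational, which is the non-exceptional case of
Moser and Webster. If $q_n$ are the denominators of the continued
fraction convergents of $\alpha$, then $\alpha$ belongs to the set
$\cB$ of \emph{Brjuno numbers} when $\sum q_n^{-1}\log q_{n+1}$ is
finite. Klingenberg proved that there is always a unique formal
attached curve, and that it converges if $\alpha$ is Diophantine
\cite{Kli85}. Gong and Stolovitch \cite{GS16} extended this to higher
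dimensions under a condition of Brjuno type, as in P\"oschel's
invariant manifold theorem \cite{Pos86}. For surfaces the outcome is
the following.

\begin{theorem}[Klingenberg, P\"oschel, Gong, Stolovitch]
  \label{thm:Klingenberg}
  If $\alpha \in \cB$, then every real analytic surface with rotation
  number $\alpha$ has an attached curve.
\end{theorem}

For the linearization of holomorphic germs in one variable, Yoccoz
showed that the Brjuno condition cannot be weakened \cite{Yoc95}. To
our knowledge, the corresponding question for Klingenberg's theorem
has remained open.

\begin{question}
  For which irrational $\alpha$ does every real analytic surface with
  rotation number $\alpha$ have an attached curve?
\end{question}

Our main result answers this question, and shows that cubic terms are
enough to destroy the curve. A \emph{cubic form} is a homogeneous
polynomial $A(z,\bar z)$ of degree three with complex coefficients.
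Measure and category refer to the space $\CC^4$ of these forms.

\begin{restatable*}{theorem}{MainTheorem}
  \label{thm:main}
  Let $z_2=p(z,\bar z)$ be a real analytic surface with irrational
  rotation number $\alpha \notin \cB$. Then the set of cubic forms $A$
  for which the surface $z_2=p(z,\bar z)+A(z,\bar z)$ has an attached
  curve is meager and has Lebesgue measure zero.
\end{restatable*}

Some exceptions must be allowed. If $p+A$ is real-valued, then the
line $z_2=0$ is an attached curve by the Morse lemma, whatever the
rotation number. Together with \autoref{thm:Klingenberg} we obtain the
following characterization.

\begin{restatable*}{corollary}{MainCorollary}
  \label{cor:main}
  For irrational $\alpha \in (0,1/2)$ and $d \ge 3$ the following are
  equivalent.
  \begin{enumerate}
  \item $\alpha$ is a Brjuno number.
  \item Every real analytic surface with rotation number $\alpha$ has
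    an attached curve.
  \item Among the surfaces \eqref{eq:surface} with rotation number
    $\alpha$ and with $p$ a polynomial of degree at most $d$, those
    with an attached curve form a set of positive measure.
  \end{enumerate}
\end{restatable*}

We also show that for $\alpha\notin\cB$ no finite jet of $M$
guarantees an attached curve (\autoref{thm:jets}).

The same method applies to area-preserving maps. At an elliptic fixed
point with Brjuno rotation number, P\"oschel's theorem gives two
complex conjugate invariant curves of the complexified map. Near such
a fixed point the map $(u,v)\mapsto(U,V)$ has a \emph{generating
  function} $L(u,U)$, defined by $dL=V\,dU-v\,du$, and we perturb the
map by perturbing $L$.

\begin{restatable*}{theorem}{AreaTheorem}
  \label{thm:area}
  Let $L$ be the generating function of a real analytic
  area-preserving map with a fixed point at the origin, with
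  eigenvalues $e^{\pm 2\pi i\alpha}$, where $\alpha\notin\cB$ is
  irrational. Then for almost every real polynomial $A(u,U)$ with
  terms of degrees three and four, the complexification of the map
  generated by $L+A$ has no invariant germ of a complex curve at the
  origin, singular or not.
\end{restatable*}

Earlier divergence results for hyperbolic surfaces concern the
normalizing transformation. Moser and Webster found surfaces which
cannot be mapped into a real hyperplane \cite{MW83}, and Gong found
surfaces in a real hyperplane which cannot be normalized \cite{Gon96}.
Both kinds exist for Brjuno numbers too, so these phenomena do not
exclude attached curves. Gong also showed that formal equivalence to
the quadric implies holomorphic equivalence for Diophantine $\alpha$,
but not for every irrational $\alpha$ \cite{Gon94,Gon04}. For the
sharpness of the Brjuno condition in this circle of problems, see the
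recent preprint of Chen \cite{Che26}. In the positive direction,
Stolovitch and Zhao proved that a surface which is not formally a
quadric meets a large family of complex curves along hyperbolas near
the origin, for every irrational $\alpha$ \cite{SZ22}. By
\autoref{thm:main}, the degenerate hyperbola through the origin is
typically missing when $\alpha\notin\cB$.

For area-preserving maps, the closest results are those of Marmi and
Davie on the complex semistandard map \cite{Mar90,Dav94}. Yoccoz's
theorem is used in \cite{CSSW21,CSW25} to obtain divergent
normalizations of planar maps from non-linearizable dynamics on an
invariant complex line. Our problem is different, because an invariant
curve may well exist although the dynamics on it is not linearizable.
Finally, P\'erez-Marco proved that in polynomial families a formal
invariant manifold converges either always or almost never
\cite{PM01}. We use this dichotomy, and our task is to decide between
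its two alternatives.

The sections are arranged as follows. Section~\ref{sec:background}
fixes the notation and states the four known theorems that we use.
Section~\ref{sec:families} treats formal invariant curves and the
dichotomy. Section~\ref{sec:coboundaries} contains the obstruction on
which everything rests, \autoref{cor:coboundary}: two explicit
polynomials are not coboundaries of the quadratic polynomial near a
non-Brjuno fixed point. Section~\ref{sec:involutions} translates
attached curves into invariant curves. In Section~\ref{sec:surfaces}
we find the quadratic polynomial inside the complexified family of
cubic surfaces and prove the main theorem, and
Section~\ref{sec:area} does the same for area-preserving maps.

\section{Background and Notation}
\label{sec:background}
Given the irrational number $\alpha$, we write
\[
  \lambda=e^{\pi i\alpha}, \qquad \mu=\lambda^2, \qquad
  P(z)=\mu z+z^2 .
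\]
If $\gamma$ is given by \eqref{eq:alpha}, then
$\gamma^{-1}=\lambda+\lambda^{-1}$, and the quadratic part of
\eqref{eq:surface} factors as
\[
  Q(z,w)=zw+\gamma(z^2+w^2)=\gamma\,(w+\lambda^{-1}z)(w+\lambda z).
\]
The symbol $O(k)$ denotes a power series without terms of degree less
than $k$. For a series $f(z,w)=O(2)$ and $s\in\CC$ we define
\[
  f_{[s]}(z,w)=s^{-2}f(sz,sw), \qquad
  f^*(z,w)=\overline{f(\bar w,\bar z)},
\]
where $f_{[0]}$ is the quadratic part of $f$. The operation $*$ is an
antilinear involution, it fixes $Q$, and it commutes with rescaling by
real $s$. A \emph{real form} of a finite-dimensional complex vector
space is the fixed set of an antilinear involution. We call a subset
of a finite-dimensional real vector space \emph{negligible} if it is a
countable union of compact sets of measure zero. Negligible sets are
meager and have measure zero.

The first result we need is the part of Yoccoz's theorem which
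concerns periodic orbits, see \cite{Yoc95} and
\cite[\S 11]{Mil06}.

\begin{theorem}[Yoccoz]
  \label{thm:Yoccoz}
  If $\alpha\notin\cB$, then every neighborhood of $0$ contains
  infinitely many periodic cycles of $P$.
\end{theorem}

The second one is a standard consequence of the lower bounds for
linear forms in logarithms \cite[Theorem 3.1]{Bak75}.

\begin{theorem}[Baker, Feldman]
  \label{thm:Baker}
  If $\mu=e^{2\pi i\alpha}$ is algebraic and not a root of unity, then
  there is $C>0$ with $|\mu^n-1|\ge n^{-C}$ for all $n\ge2$.
\end{theorem}

This inequality gives $\log q_{n+1}=O(\log q_n)$ and hence
$\alpha\in\cB$. Thus \emph{$\mu$ is transcendental whenever
  $\alpha\notin\cB$}.

The third result is a special case of the theorem in \cite{Pos86}. The
divisors which occur in this case are $\mu^n-\mu^{\pm1}$ with
$n\ge2$, so that P\"oschel's condition reduces to $\alpha\in\cB$.

\begin{theorem}[P\"oschel]
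  \label{thm:Poeschel}
  Let $F$ be a holomorphic germ of $(\CC^2,0)$ with eigenvalues $\mu$
  and $\mu^{-1}$. If $\alpha\in\cB$, then $F$ has a nonsingular
  invariant complex curve tangent to the eigenline of $\mu$.
\end{theorem}

The last one is the Bernstein--Walsh inequality in several variables.
It applies because subsets of $\R^m$ of positive measure are not
pluripolar, see \cite[Chapter 5]{Klk91}.

\begin{theorem}[Bernstein, Walsh, Siciak]
  \label{thm:BW}
  Let $E\subset\R^m$ be a compact set of positive Lebesgue measure,
  and let $K\subset\CC^m$ be compact. Then there is $C\ge1$ such that
  $\max_K|h|\le C^n\max_E|h|$ for all $n$ and all polynomials $h$ of
  degree at most $n$.
\end{theorem}

\section{Invariant Curves in Polynomial Families}
\label{sec:families}
Let us first describe how families will be used. Suppose that many
real perturbations of a given system have a convergent invariant
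curve. The coefficients of the curve are polynomials of controlled
degree in the parameters, so convergence spreads to all complex
parameters. If a rescaling is included among the parameters, it also
spreads to the limit in which the nonlinear terms of the given system
have disappeared. Among the complex systems in this limit we will find
one with an explicit invariant curve, on which the dynamics is $P$.
The derivative of the curve with respect to a parameter then solves a
cohomological equation over $P$, and we will show that this equation
has no holomorphic solution.

In this section all germs of $(\CC^2,0)$ have the same linear part,
with eigenvalues $\mu$ and $\mu^{-1}$. We fix linear coordinates in
which it is $(x,y)\mapsto(\mu x,\mu^{-1}y)$. The following facts are
standard.

\begin{proposition}
  \label{prop:formal}
  Such a germ $F$ has nonsingular formal invariant curves $\Gamma_+$
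  and $\Gamma_-$, tangent to the eigenlines of $\mu$ and $\mu^{-1}$,
  respectively. No other irreducible formal curve is invariant under
  any iterate of $F$. The curve $\Gamma_+$ is a graph
  \[
    y=\psi(x)=\sum_{n\ge2}\psi_nx^n,
  \]
  and $\psi_n$ is a polynomial in the nonlinear Taylor coefficients of
  $F$. It is weighted homogeneous of weight $n-1$ if the coefficients
  of order $j$ are given weight $j-1$.
\end{proposition}

\begin{proof}
  The graph is invariant under $F=(F_1,F_2)$ iff
  $F_2(x,\psi(x))=\psi(F_1(x,\psi(x)))$. Comparing coefficients of
  $x^n$ expresses $(\mu^n-\mu^{-1})\psi_n$ as a polynomial in
  $\psi_2,\dots,\psi_{n-1}$ and the coefficients of $F$. Hence there
  is a unique solution, and it is polynomial in the coefficients.
  Replacing $F$ by $s^{-1}F(sx,sy)$ multiplies its coefficients of
  order $j$ by $s^{j-1}$ and replaces $\psi$ by $s^{-1}\psi(sx)$,
  which proves the homogeneity. The curve $\Gamma_-$ is obtained in
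  the same way.

  After a formal change of coordinates tangent to the identity,
  $\Gamma_+$ and $\Gamma_-$ are the axes. Then $F^k=(xu_1,yu_2)$ with
  $u_1(0)=\mu^k$ and $u_2(0)=\mu^{-k}$. Any other irreducible formal
  curve has a primitive parametrization $c(\zeta)$ whose two
  components have finite orders $a,b\ge1$. If it is invariant under
  $F^k$, then $F^k\circ c=c\circ\theta$ for a formal series
  $\theta(\zeta)=\nu\zeta+O(2)$. The leading terms give $\nu^a=\mu^k$
  and $\nu^b=\mu^{-k}$. So $\mu^{k(a+b)}=1$, which is impossible for
  $k \ge 1$.
\end{proof}

\begin{definition}
  A family of germs $F_t$, $t\in\CC^m$, with the given linear part is
  \emph{admissible} if for every $n\ge2$ the Taylor coefficients of
  order $n$ are polynomials in $t$ of degree less than $n$.
\end{definition}

The degree condition and its name are taken from Geyer's work in one
variable \cite{Gey19}. The next proposition is a form of
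P\'erez-Marco's dichotomy \cite{PM01}, which develops ideas of
Ilyashenko \cite{Ily79} and Yoccoz \cite{Yoc95}. We give the proof,
since we need real parameters and joint analyticity.

\begin{proposition}
  \label{prop:dichotomy}
  Let $F_t$ be an admissible family, let $y=\psi(t,x)$ be its formal
  curve $\Gamma_+$, and let $V$ be a real form of $\CC^m$. If the set
  $E$ of all $t\in V$ for which $\Gamma_+$ converges is not
  negligible, then $\psi$ is holomorphic in a neighborhood of
  $\CC^m\times\{0\}$.
\end{proposition}

\begin{proof}
  After a linear change of parameters, $V=\R^m$. By
  \autoref{prop:formal}, $\psi_n(t)$ is a polynomial of degree less
  than $n$. The set $E$ is the union of the compact sets
  \[
    E_k=\{t\in\R^m : |t|\le k \text{ and } |\psi_n(t)|\le k^n
    \text{ for all } n\ge2\},
  \]
  so some $E_k$ has positive measure. For every closed ball
  $K\subset\CC^m$, \autoref{thm:BW} gives a constant $C$ with
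  $|\psi_n|\le(Ck)^n$ on $K$ for all $n$. The series
  $\sum\psi_n(t)x^n$ therefore converges uniformly for $t\in K$ and
  $|x|\le(2Ck)^{-1}$.
\end{proof}

\section{Coboundaries of the Quadratic Polynomial}
\label{sec:coboundaries}
\begin{definition}
  Let $f(z)=\mu z+O(2)$ and $G$ be holomorphic near $0$. We call $G$ a
  \emph{coboundary} of $f$ if $G=\phi\circ f-\phi$ for some function
  $\phi$ holomorphic near $0$.
\end{definition}

Every $G$ with $G(0)=0$ is a formal coboundary, because $\mu$ is not a
root of unity. The classical obstruction to convergence is that a
coboundary has sum zero over every cycle close to the origin. Yoccoz's
theorem provides such cycles for $P$, but it does not locate them
precisely enough to estimate these sums. We avoid estimates by using
that $\mu$ is transcendental. This allows us to compute with an
absolute value in which $\mu$ is large.

\begin{proposition}
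  \label{prop:sums}
  Assume that $\mu$ is transcendental, and let $(z_1,\dots,z_n)$ be a
  cycle of $P$ of minimal period $n\ge2$, with indices taken modulo
  $n$. Then
  \[
    \sum_{i=1}^n z_i^3\ne0 \qquad\text{and}\qquad
    \sum_{i=1}^n z_i^2\,(z_{i+1}-z_i)\ne0 .
  \]
\end{proposition}

\begin{proof}
  The field $\Q(\mu)$ is a field of rational functions, so it carries
  the non-archimedean absolute value
  $\|g(\mu)/h(\mu)\|=2^{\deg g-\deg h}$, where $g$ and $h$ are nonzero
  polynomials over $\Q$. We have $\|\mu\|=2$, and $\|k\|=1$ for every
  nonzero integer $k$. The points $z_i$ are algebraic over $\Q(\mu)$,
  and we extend $\|\cdot\|$ to the field which they generate.

  If $\|z\|>2$, then $\|P(z)\|=\|z\|^2>\|z\|$. Hence $\|z_i\|\le2$ for
  all $i$, and so
  \[
    \|z_i\|\,\|z_i+\mu\|=\|z_{i+1}\|\le2 .
  \]
  By the ultrametric inequality one of the two factors is at least
  $\|\mu\|=2$, so the other one is at most $1$. This means that
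  \[
    z_i=-e_i\mu+r_i \quad\text{with}\quad e_i\in\{0,1\}
    \quad\text{and}\quad \|r_i\|\le1 .
  \]
  Suppose that all $e_i$ are equal. Then $\|\mu+z_i+z_{i+1}\|=2$ for
  all $i$. Applying the identity
  \[
    z_{i+2}-z_{i+1}=(z_{i+1}-z_i)(\mu+z_i+z_{i+1})
  \]
  once around the cycle gives $\|z_2-z_1\|=2^n\|z_2-z_1\|$, which
  contradicts $z_1\ne z_2$. Therefore both of the integers
  \[
    k=\#\{i: e_i=1\} \qquad\text{and}\qquad
    l=\#\{i: e_i=1,\ e_{i+1}=0\}
  \]
  are positive. Expanding the two sums, we find
  \[
    \sum z_i^3=-k\mu^3+r \qquad\text{and}\qquad
    \sum z_i^2(z_{i+1}-z_i)=l\mu^3+r',
  \]
  with $\|r\|\le4$ and $\|r'\|\le4$. Since
  $\|k\mu^3\|=\|l\mu^3\|=8$, neither sum vanishes.
\end{proof}

\begin{corollary}
  \label{cor:coboundary}
  If $\alpha\notin\cB$, then neither $z^3$ nor $z^2(P(z)-z)$ is a
  coboundary of $P$.
\end{corollary}

\begin{proof}
  Let $G$ be one of the two polynomials, and suppose that
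  $G=\phi\circ P-\phi$ in a neighborhood of $0$. As $P$ has only two
  fixed points, \autoref{thm:Yoccoz} gives a cycle of period at least
  two in this neighborhood, and the sum of $G$ over this cycle is
  zero. But $\mu$ is transcendental by \autoref{thm:Baker}, so this
  contradicts \autoref{prop:sums}.
\end{proof}

\begin{example}
  The rational map $(x,y)\mapsto\bigl(P(x),(y+3x^2)/P'(x)\bigr)$ has
  Jacobian one. A graph $y=\phi'(x)$ is invariant iff
  $\phi\circ P-\phi=x^3$. Thus its curve $\Gamma_+$ converges iff
  $\alpha\in\cB$.
\end{example}

\section{Moser--Webster Involutions}
\label{sec:involutions}
In this section we recall the involutions of Moser and Webster
\cite{MW83} and their relation to asymptotic curves, which is due to
Klingenberg \cite{Kli85}. It is important for us to drop the reality
condition, so we include the proofs.

\subsection{Complex Pairs}
A \emph{pair} $(p,q)$ consists of two convergent power series in
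$(z,w)$, both of the form $Q+O(3)$. The divided difference
\[
  \frac{p(z,w')-p(z,w)}{w'-w}=z+\gamma(w+w')+O(2)
\]
is holomorphic and symmetric in $w$ and $w'$. By the implicit function
theorem, its zero set defines a holomorphic involution
$\tau_1(z,w)=(z,w')$. Near the origin, the orbits of $\tau_1$ are the
fibers of the finite map $\pi(z,w)=(z,p(z,w))$. Exchanging the roles
of the variables and using $q$ in place of $p$, we obtain an
involution $\tau_2$ which preserves $w$ and $q$. Explicitly,
\[
  \tau_1(z,w)=(z,\,-w-\gamma^{-1}z+O(2)), \qquad
  \tau_2(z,w)=(-z-\gamma^{-1}w+O(2),\,w).
\]
If $p$ and $q$ depend holomorphically on a parameter, then so do
$\tau_1$ and $\tau_2$. We put $\sigma=\tau_2\circ\tau_1$.

The linear parts of $\tau_1$ and $\tau_2$ act by
\[
  (z,-\lambda^{-1}z)\ \overset{\tau_1}{\longmapsto}\ (z,-\lambda z)\
  \overset{\tau_2}{\longmapsto}\ (\mu z,-\lambda z)
  =\mu\,(z,-\lambda^{-1}z).
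\]
So both of them exchange the lines $\ell_+=\{w=-\lambda^{-1}z\}$ and
$\ell_-=\{w=-\lambda z\}$, and $\ell_\pm$ is an eigenline of $\sigma$
with eigenvalue $\mu^{\pm1}$. We write the formal invariant curves
$\Gamma_\pm$ of $\sigma$ as graphs $w=\rho_\pm(z)$.

\begin{proposition}
  \label{prop:pair}
  For every pair we have $\tau_1(z,\rho_+(z))=(z,\rho_-(z))$ and
  \begin{align}
    p(z,\rho_+(z))&=p(z,\rho_-(z)), \label{eq:p}\\
    q(\rho_+^{-1}(w),w)&=q(\rho_-^{-1}(w),w). \label{eq:q}
  \end{align}
  If in a family of pairs the coefficients of order $j$ are
  polynomials of degree at most $j-2$ in the parameters, then the maps
  $\sigma$ form an admissible family.
\end{proposition}

\begin{proof}
  Since $\tau_j\sigma\tau_j=\sigma^{-1}$, both involutions permute the
  irreducible formal invariant curves of $\sigma$. They exchange the
  tangents $\ell_\pm$, so by \autoref{prop:formal} they exchange
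  $\Gamma_+$ and $\Gamma_-$. The three identities follow because
  $\tau_1$ preserves $z$ and $p$, while $\tau_2$ preserves $w$ and
  $q$.

  Solving the implicit equations term by term shows that the
  coefficients of $\sigma$ are polynomials in the coefficients of $p$
  and $q$ of order at least three. Replacing $(p,q)$ by
  $(p_{[s]},q_{[s]})$ multiplies the coefficients of order $j$ by
  $s^{j-2}$ and replaces $\sigma$ by $s^{-1}\sigma(sz,sw)$. Hence the
  coefficients of $\sigma$ of order $n$ have weight $n-1$ when those
  of $p$ and $q$ of order $j$ have weight $j-2$. This gives the last
  claim.
\end{proof}

\subsection{Real Surfaces}
To the surface $M$ in \eqref{eq:surface} we associate the pair
$(p,p^*)$. The antiholomorphic involution $\kappa(z,w)=(\bar w,\bar z)$
then carries the equation defining $\tau_1$ to the one defining
$\tau_2$. Thus $\kappa\tau_1\kappa=\tau_2$ and
$\kappa\sigma\kappa=\sigma^{-1}$. The map $\pi$ identifies the fixed
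set $\{w=\bar z\}$ of $\kappa$ with $M$.

\begin{proposition}
  \label{prop:attached}
  The surface $M$ has an attached curve iff $\Gamma_+$ converges. In
  this case the attached curve is unique and nonsingular, and it meets
  $M$ in exactly two curves, which are transverse.
\end{proposition}

\begin{proof}
  Let $X$ be an attached curve. The two real curves in $X\cap M$ can
  be written as $z=c_j(\zeta)$ with $\zeta$ real and $c_j'(0)\ne0$.
  Their complexifications $C_1$ and $C_2$, parametrized by
  $\zeta\mapsto(c_j(\zeta),\overline{c_j(\bar\zeta)})$, are distinct,
  nonsingular, and $\kappa$-invariant. The identity theorem gives
  $\pi(C_j)\subseteq X$. Since $\pi$ is finite and $X$ is irreducible,
  $\pi(C_j)=X$ as germs. It follows that
  $C_2\subseteq\pi^{-1}(X)=C_1\cup\tau_1(C_1)$, and so
  $C_2=\tau_1(C_1)$. Applying $\kappa$ gives $C_2=\tau_2(C_1)$. Both
  curves are therefore invariant under $\sigma$, and by
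  \autoref{prop:formal} they are $\Gamma_+$ and $\Gamma_-$. In
  particular $\Gamma_+$ converges and $X=\pi(\Gamma_+)$.

  Conversely, if $\Gamma_+$ converges, then so does
  $\Gamma_-=\tau_1(\Gamma_+)$. Since $|\lambda|=1$, the involution
  $\kappa$ preserves each of the lines $\ell_\pm$, and hence each of
  the curves $\Gamma_\pm$. Its fixed sets in $\Gamma_+$ and $\Gamma_-$
  are two transverse nonsingular real analytic curves. The graph
  $X=\{z_2=p(z,\rho_+(z))\}$ satisfies
  $\pi^{-1}(X)=\Gamma_+\cup\Gamma_-$, so it meets $M$ exactly in the
  images of these two curves.
\end{proof}

Note that this proposition and \autoref{thm:Poeschel} give
\autoref{thm:Klingenberg}.

\section{Surfaces without Attached Curves}
\label{sec:surfaces}
We now show that any unsolvable cohomological equation produces
surfaces without attached curves. Let $f(z)=\mu z+O(2)$ and
$G(z)=O(3)$ be convergent, and define
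\begin{equation}
  \label{eq:RS}
  R(z,w)=\frac{\gamma}{\lambda}\,(w+\lambda^{-1}z)\,(f(z)-\mu z),
  \qquad
  S(z,w)=\frac{\lambda\,w\,G(z)}{f(z)-z}.
\end{equation}
Since $f(z)-z$ has a simple zero at the origin, $R$ and $S$ are
convergent series of order at least three.

\begin{proposition}
  \label{prop:perturb}
  Assume that $G$ is not a coboundary of $f$. Let $\cA$ be a
  finite-dimensional complex vector space of convergent series of
  order at least three which contains $R$ and $S$ and is invariant
  under $*$. Then for every convergent $p=Q+O(3)$, the set of all
  $(s,A)\in\R\times\cA$ for which the surface
  $z_2=(p_{[s]}+A)(z,\bar z)$ has an attached curve is negligible.
\end{proposition}

\begin{proof}
  Consider the pairs
  \[
    \bigl(p_{[s]}+A,\ (p^*)_{[s]}+B\bigr), \qquad
    t=(s,A,B)\in\CC\times\cA\times\cA .
  \]
  Their coefficients of order $j\ge3$ have degree at most $j-2$ in
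  $t$, so the maps $\sigma$ form an admissible family by
  \autoref{prop:pair}. The surfaces in the statement correspond to the
  real form $\{s\in\R,\ B=A^*\}$. Assume that the claim is false. By
  Propositions~\ref{prop:attached} and~\ref{prop:dichotomy}, the curve
  $\Gamma_+$ then converges for every complex $t$ and depends
  holomorphically on $t$.

  We restrict to the complex line $t=(0,R+\eps S,R)$, $\eps\in\CC$. On
  this line the pair is $(N+\eps S,N)$, where
  \[
    N(z,w)=Q(z,w)+R(z,w)
    =\gamma\,(w+\lambda^{-1}z)\,(w+\lambda^{-1}f(z)).
  \]
  The function $\rho_+(\eps,z)$ is holomorphic near $(0,0)$. So is
  $\rho_-(\eps,z)$, which is the second component of
  $\tau_1(z,\rho_+(\eps,z))$. Let $H(\eps,w)$ be the common value of
  the two sides of \eqref{eq:q}. It is holomorphic near $(0,0)$, and
  \[
    N(z,\rho_\pm(\eps,z))=H(\eps,\rho_\pm(\eps,z))
  \]
  for both signs. Therefore \eqref{eq:p} becomes
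  \begin{equation}
    \label{eq:H}
    H(\eps,\rho_-)-H(\eps,\rho_+)
    =\eps\,\bigl(S(z,\rho_+)-S(z,\rho_-)\bigr).
  \end{equation}

  For $\eps=0$ both involutions preserve $N$, so $\sigma$ preserves
  the zero set of $N$. This set consists of two nonsingular curves
  tangent to $\ell_+$ and $\ell_-$, and these must be $\Gamma_+$ and
  $\Gamma_-$. Hence
  \[
    \rho_+(0,z)=-\lambda^{-1}z, \qquad
    \rho_-(0,z)=-\lambda^{-1}f(z), \qquad H(0,w)\equiv0 .
  \]
  Now we differentiate \eqref{eq:H} with respect to $\eps$ at
  $\eps=0$. The derivatives of $\rho_\pm$ do not contribute, because
  $\partial_wH(0,w)\equiv0$. With
  $\phi(z)=\partial_\eps H(0,-\lambda^{-1}z)$ we obtain
  \[
    \phi(f(z))-\phi(z)
    =S(z,-\lambda^{-1}z)-S(z,-\lambda^{-1}f(z))=G(z).
  \]
  Since $\phi$ is holomorphic near $0$, this contradicts the
  assumption on $G$.
\end{proof}

It remains to insert the result of Section~\ref{sec:coboundaries}.

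\MainTheorem
\begin{proof}
  Take $f=P$ and $G(z)=z^2(P(z)-z)$, which is not a coboundary by
  \autoref{cor:coboundary}. Then \eqref{eq:RS} gives
  \[
    R=\gamma\lambda^{-1}z^2(w+\lambda^{-1}z)
    \qquad\text{and}\qquad S=\lambda z^2w ,
  \]
  so \autoref{prop:perturb} applies to the space $\cA$ of cubic forms.
  Let $E\subset\R\times\cA$ be the resulting negligible set, and let
  $E_s\subset\cA$ be its slice at $s$. The set in the theorem is
  $E_1$, and it is a countable union of compact sets.

  For real $s\ne0$ the linear map $(z,z_2)\mapsto(z/s,z_2/s^2)$
  carries the surface defined by $p+A$ to the one defined by
  $p_{[s]}+sA$. Thus $E_s=sE_1$. By Fubini's theorem $E_s$ has measure
  zero for some $s\ne0$, so $E_1$ is negligible.
\end{proof}

\MainCorollary
\begin{proof}
  \autoref{thm:Klingenberg} says that (1) implies (2), and (2) clearly
  implies (3). The set in (3) is measurable, as it is the set where a
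  power series with continuously varying coefficients converges. If
  $\alpha\notin\cB$, then by \autoref{thm:main} each slice obtained by
  fixing the terms of degree at least four has measure zero. So (3)
  fails by Fubini's theorem.
\end{proof}

If we do not insist on polynomials, the perturbation can be chosen to
vanish to any prescribed order.

\begin{theorem}
  \label{thm:jets}
  Let $z_2=p(z,\bar z)$ be a real analytic surface with irrational
  rotation number $\alpha\notin\cB$, and let $k\ge3$. Then there is a
  convergent series $\tilde p=p+O(k)$ such that the surface
  $z_2=\tilde p(z,\bar z)$ has no attached curve.
\end{theorem}

\begin{proof}
  Truncating the formal linearization of $P$, we find a polynomial
  $h(z)=z+O(2)$ with $f=h^{-1}\circ P\circ h=\mu z+O(k)$. By
  \autoref{cor:coboundary}, $h(z)^3$ is not a coboundary of $f$. It is
  a formal coboundary, so there is a polynomial $\chi$ with
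  \[
    G(z)=h(z)^3-\chi(f(z))+\chi(z)=O(k),
  \]
  and $G$ is not a coboundary of $f$ either. The series $R$ and $S$ in
  \eqref{eq:RS} now have order at least $k$. Applying
  \autoref{prop:perturb} to the span of $R$, $S$, $R^*$ and $S^*$, we
  get a real $s\ne0$ and a series $A=O(k)$ such that the surface
  defined by $p_{[s]}+A$ has no attached curve. It is linearly
  equivalent to the surface defined by $\tilde p=p+A_{[1/s]}$.
\end{proof}

\section{Area-Preserving Maps}
\label{sec:area}
Let $(u,v)\mapsto(U,V)$ be a real analytic area-preserving map which
fixes the origin, with eigenvalues $\mu^{\pm1}$. Its linear part has
no real eigenvector, so $\partial U/\partial v\ne0$ at the origin, and
$(u,U)$ are local coordinates. The closed form $V\,dU-v\,du$ is the
differential of a function
\[
  L(u,U)=au^2+buU+cU^2+O(3), \qquad b\ne0 .
\]
Conversely, every real analytic $L$ with this quadratic part generates
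an area-preserving map with the same linear part. In the coordinates
$(u,U)$ the map is $T(u,U)=(U,U')$, where $U'$ is determined by
\begin{equation}
  \label{eq:EL}
  \partial_2L(u,U)+\partial_1L(U,U')=0 .
\end{equation}
This equation defines a holomorphic germ $T$ for complex $L$ as well.
Its linearization is $bu+2(a+c)U+bU'=0$. Hence
$2(a+c)=-b(\mu+\mu^{-1})$, and the eigenline of $\mu$ is $U=\mu u$.
With $\beta=-b/(2\mu)$, the quadratic part of $L$ can be written as
\begin{equation}
  \label{eq:square}
  L_{[0]}(u,U)=\beta\,(U-\mu u)^2+(c-\beta)(U^2-u^2).
\end{equation}

\AreaTheorem
\begin{proof}
  Let $\cA$ be the space of complex polynomials in $(u,U)$ with terms
  of degrees three and four, and consider the germs $T$ generated by
  $L_{[s]}+A$ for $(s,A)\in\CC\times\cA$. The coefficients of $T$ are
  polynomials in the coefficients of order at least three of the
  generating function, and rescaling this function by $s$ replaces $T$
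  by $s^{-1}T(su,sU)$. As in \autoref{prop:pair}, it follows that the
  family is admissible.

  We claim that the set of real $(s,A)$ for which $\Gamma_+$ converges
  is negligible. If not, then by \autoref{prop:dichotomy} the curve
  $\Gamma_+$ converges for all complex parameters and depends
  holomorphically on them. We take $s=0$ and
  \[
    A=\beta\,\bigl(u^4-2u^2(U-\mu u)+\eps u^3\bigr).
  \]
  By \eqref{eq:square} the generating function is then
  $\beta K_\eps+(c-\beta)(U^2-u^2)$, where
  \[
    K_\eps(u,U)=(U-P(u))^2+\eps u^3 .
  \]
  Multiples of $U^2-u^2$ cancel in \eqref{eq:EL}, so $K_\eps$ defines
  the same germ $T$. Write $\Gamma_+$ as $U=\rho(u)$, where $\rho$ is
  holomorphic in $(\eps,u)$ near $(0,0)$. Invariance means that
  \begin{equation}
    \label{eq:invariance}
    \partial_2K_\eps(u,\rho(u))
    +\partial_1K_\eps(\rho(u),\rho(\rho(u)))=0 .
  \end{equation}
  Define
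  \[
    W(\eps,u)=-\int_0^u\partial_1K_\eps(x,\rho(x))\,dx .
  \]
  By \eqref{eq:invariance} we have
  $\partial_2K_\eps(u,\rho(u))=(\partial_uW)(\eps,\rho(u))$. So the
  two sides of
  \begin{equation}
    \label{eq:action}
    (\rho(u)-P(u))^2+\eps u^3=W(\eps,\rho(u))-W(\eps,u)
  \end{equation}
  have the same derivative in $u$. Both vanish at $u=0$, so they are
  equal.

  The gradient of $K_0$ vanishes on the curve $U=P(u)$. Hence $\rho=P$
  solves \eqref{eq:invariance} for $\eps=0$, this curve is $\Gamma_+$,
  and $W(0,u)\equiv0$. Differentiating \eqref{eq:action} at $\eps=0$
  now gives $u^3=\phi(P(u))-\phi(u)$ with
  $\phi(u)=\partial_\eps W(0,u)$. This contradicts
  \autoref{cor:coboundary} and proves the claim.

  For real $s\ne0$ the germs generated by $L+A$ and $L_{[s]}+A_{[s]}$
  are linearly conjugate, and $A\mapsto A_{[s]}$ is a linear
  isomorphism. By Fubini's theorem, the curve $\Gamma_+$ of $L+A$
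  diverges for almost every real $A$. Its complex conjugate $\Gamma_-$
  then diverges too. Every irreducible component of an invariant germ
  of a complex curve is invariant under an iterate of $T$, so by
  \autoref{prop:formal} there is no such germ.
\end{proof}

Our method does not decide whether an individual surface has an
attached curve. For example, the surface
$z_2=z\bar z+\gamma(z^2+\bar z^2+z^2\bar z)$ leads to the second
iterate of an area-preserving quadratic H\'enon map, and we do not
know whether it can have an attached curve for some
$\alpha\notin\cB$. We also leave aside the optimal condition for the
attached submanifolds of higher dimension in \cite{GS16}, where
several rotation numbers interact.

\end{document}
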